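\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[margin=1.1in]{geometry}

\def\bd{{\bf d}}
\def\BB{\mathcal{B}}
\def\EE{\mathcal{E}}
\def\FF{\mathcal{F}}
\def\D{\Delta}
\def\a{\alpha}
\def\e{\varepsilon}
\def\om{\omega}
\def\s{\sigma}
\def\t{\tau}
\newcommand{\tO}{\widetilde O}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Prob}[1]{\mathrm{Pr}\left\{#1\right\}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Bin}{Bin}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}[section]

\title{Balance is the Only Obstruction to Hamiltonicity\\ in Random Graphs with a Fixed Degree Sequence}
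\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G_{n,\bd}$ be a uniformly random graph with degree sequence $\bd$. We show that there is a constant $c>0$ such that, for every $\bd$ whose maximum degree lies between $3$ and $n^c$, with probability at least $1-n^{-c}$ the graph $G_{n,\bd}$ is Hamiltonian if and only if it has a fractional 2-factor. Nothing else is assumed. The sequence may contain vertices of degree two, it need not converge or have bounded average, and it may lie exactly on the boundary between the Hamiltonian and non-Hamiltonian regimes.
\end{abstract}

\section{Introduction}

Given a graphical sequence $\bd=(d_1,\dots,d_n)$ with minimum $\delta$ and maximum $\D$, let $G_{n,\bd}$ be uniform among the simple graphs with these degrees. Frieze's survey \cite{Frieze} asks when $G_{n,\bd}$ has a Hamilton cycle with high probability (whp). Many sparse random graphs are uniform given their degrees, so the question contains several well-studied special cases.

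Robinson and Wormald \cite{RW} settled the regular case, where degree 3 is enough. The random graph $G^{(3)}_{n,an}$ with $an$ edges and minimum degree at least 3 is Hamiltonian whp for $a>2.66\dots$, by Anastos and Frieze \cite{AF}. The $k$-core of the Erd\H{o}s--R\'enyi graph is Hamiltonian whp for $k\ge15$ by Krivelevich, Lubetzky and Sudakov \cite{KLS}, and for $k\ge4$ by Anastos \cite{AnastosCores}. Cooper, Frieze and Krivelevich \cite{CFK} treated a class of irregular sequences of large average degree. They also observed that no bound on the minimum degree suffices in general.

The relevant obstruction is measured by
$$
\beta_2(G)=\max_{A\cap B=\emptyset}\ e(A,B)+2(|A|-|B|)-d(A),
$$
where $d(A)$ is the degree sum of $A$. We have $\beta_2(G)\ge0$. Equality holds exactly when $G$ has a \emph{fractional 2-factor}, meaning edge weights in $[0,1]$ that sum to 2 at every vertex. Such graphs are called \emph{balanced}, and every Hamiltonian graph is balanced.

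The closest earlier work is by Johansson \cite{Johansson}, who proved a partial converse. He assumes that $\delta\ge4$, that the average degree is bounded, that the tail is light, and that for each $D$ a positive fraction of the degrees exceed $D$. He further assumes \emph{strong} balance: whp the expression in the maximum is at most $-\theta|A|$ for a fixed $\theta>0$. Under these conditions $G_{n,\bd}$ is Hamiltonian whp. He conjectured that $\delta\ge3$ is enough and that the condition on large degrees can be dropped.

\subsection{Main result}

We prove the full converse. No margin $\theta$ is needed, and the only condition on $\bd$ concerns its largest entry.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all large $n$ and every graphical sequence $\bd$ with $3\le\D\le n^c$,
$$
\Prob{\beta_2(G_{n,\bd})=0\text{ and $G_{n,\bd}$ is not Hamiltonian}}\le n^{-c}.
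$$
\end{theorem}

The bound is uniform in $\bd$. It therefore holds throughout every critical window, where balance is decided by random fluctuations. The condition $\D\ge3$ is needed because a random 2-regular graph is whp disconnected. Some upper bound on $\D$ is needed too: for $\bd=(n-1,3,\dots,3)$ there is always a 2-factor, and whp no Hamilton cycle.

\begin{corollary}\label{cor:main}
Let $3\le\D\le n^c$.
\begin{enumerate}[(i)]
\item The probabilities that $G_{n,\bd}$ is balanced, has a 2-factor, and is Hamiltonian differ by at most $n^{-c}$. One maximum flow computation decides Hamiltonicity correctly with probability at least $1-n^{-c}$.
\item The probability that $G_{n,\bd}$ is $3/2$-tough but not Hamiltonian is at most $n^{-c}$.
\end{enumerate}
\end{corollary}

Part (ii) holds because every $3/2$-tough graph on at least three vertices has a fractional 2-factor \cite{LiuZhang}. The theorem also converts known results on 2-factors into results on Hamilton cycles. Anastos \cite{AnastosFactors} showed that whp $G^{(3)}_{n,an}$ has a 2-factor for fixed $a>3/2$, as does the 3-core of $G_{n,m}$ if it is non-empty. Conditioning on the degrees shows that these graphs are Hamiltonian whp (for $m=O(n)$).

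Our constant $c$ is very small, so Theorem~\ref{thm:main} does not cover the light-tailed sequences with $n^c<\D\le n^{1/6}$ that are allowed in \cite{Johansson}. It also does not give a closed formula for the probability of being balanced.

\subsection{Proof outline}

We use neither rotations nor expansion of large sets. We prescribe the status of a small polynomial number of random edges and study subgraphs of maximum degree two that obey these prescriptions. There are three steps.

First, a balanced $G_{n,\bd}$ is unlikely to be only barely balanced: almost all of the prescriptions can be met fractionally. To prove this we calculate the effect of a random switching on the deficiency. When the edges are constrained, this effect is correlated with the degrees involved, and symmetry forces the correlation to be small. Second, the optimum of a linear program with random weights has few cycles, and loses little when it is rounded. Third, suppose that a cycle or a deficient vertex cannot be removed. We hide a bounded number of nearby vertices among the prescribed edges. The hidden vertices turn out to be of a rare kind, so the original situation was unlikely. This leaves spanning systems of paths, which random edges join into a Hamilton cycle.

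Several ideas come from elsewhere. The equations of Section~\ref{sec:equations} are the cavity equations for $b$-matchings, see Salez \cite{Salez}. We obtain them at finite $n$ by a random perturbation modelled on the pinning method, as used in \cite{CEGHR}. Patching an optimal cycle cover that has few cycles goes back to Karp \cite{Karp}; see Frieze \cite{FriezeTSP} for the undirected case. Section~\ref{sec:stiff} combines the halving and leave-one-out arguments of learning theory \cite{HLW}.

\section{Deficiency, samples and marks}\label{sec:defs}

Write $G=G_{n,\bd}$ and $M=\sum_v d(v)$, and let $\BB$ be the event $\beta_2(G)=0$. A vertex of degree at most 1 rules out $\BB$, so we assume $\delta\ge2$.

The notation $\tO(f)$ stands for a quantity bounded by $f\cdot(\D\ln n)^C$ with $C$ an absolute constant. An event is \emph{negligible} if it has probability $\tO(n^{-\kappa})$ for an absolute $\kappa>0$. The constant $c$ is chosen last, so that every factor $\tO(1)$ below is much smaller than every fixed power of $n$ that occurs. It then suffices to show that the event in Theorem~\ref{thm:main} is negligible. We ignore rounding.

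\subsection{Deficiency}

An \emph{instance} $I=(H,b^-,b^+)$ is a graph $H$ on a vertex set $V$ with two integer functions $b^-\le b^+$ on $V$. For $y\in\{-1,0,1\}^V$ let
$$
\val_I(y)=\sum_{y_v=1}b^-(v)-\sum_{y_v=-1}b^+(v)-\sum_{uv\in H}(y_u+y_v)_+,\qquad D(I)=\max_y\val_I(y)\ge0 .
$$
For $X,Y\subseteq V$ let $g(X,Y)=b^-(X)-b^+(Y)-\#\{(u,v):uv\in H,\ u\in X,\ v\notin Y\}$. Then
\begin{equation}\label{eq:g}
g(X,Y)=\val_I(\one_X-\one_Y)-(b^+-b^-)(X\cap Y)-e\big(X\cap Y,\,V\setminus(X\cup Y)\big),
\end{equation}
so $D(I)=\max g$. Suppose $b^-=b^+=b\ge0$. The max-flow min-cut theorem in the bipartite double cover of $H$ gives
\begin{equation}\label{eq:LP}
D(I)=\min\Big\{\sum_v b(v)-2\sum_e x_e\ :\ x\in[0,1]^{H},\ \sum_{e\ni v}x_e\le b(v)\text{ for all }v\Big\}.
\end{equation}
In particular $D(G,2,2)=\beta_2(G)$. Deleting an edge, or changing one value of $b^\pm$ by one, changes $D$ by at most 2.

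\subsection{Samples}

\begin{lemma}\label{lem:edges}
If $Q$ is a graph on $V(G)$ with $O(1)$ edges, then $\Prob{Q\subseteq G}\le(\D^2/n)^{e(Q)}$.
\end{lemma}
\begin{proof}
Suppose $uv\in Q\subseteq G$. For at least $M-O(\D^2)\ge n$ oriented edges $u'v'\notin Q$, replacing $uv,u'v'$ by $uu',vv'$ gives a simple graph. That graph contains $Q-uv$ and arises in at most $\D^2$ ways. Now use induction.
\end{proof}

In particular, the expected number of cycles of bounded length is $\tO(1)$.

A \emph{sample} starts from independent, uniformly random oriented edges of $G$. By a rule fixed in advance, each end of each edge is either a \emph{leaf} or an \emph{inner vertex}. At an inner vertex we expose either one further random edge, or all further edges in random order (a \emph{star}). The new ends are also leaves. The sample is \emph{separated} if its pieces are vertex-disjoint trees and $G$ has no other edges among their vertices. By Lemma~\ref{lem:edges}, a sample with $k$ pieces is separated with probability $1-\tO(k^2/n)$.

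The probability of a given graph together with a given sample depends only on the degrees of the inner vertices. Permuting the leaves of a separated sample among their positions produces another simple graph with degrees $\bd$, and another separated sample, with the same unexposed edges. Hence, given separation and everything except the arrangement of some of the leaves, that arrangement is uniformly random. We call this \emph{shuffling}.

\begin{lemma}\label{lem:two}
If more than $n^{0.9}$ vertices have degree 2, then $\BB$ is negligible.
\end{lemma}
\begin{proof}
If a vertex $u$ has three neighbours of degree 2, take these as $A$ and $B=\{u\}$ to see that $\beta_2(G)>0$. Let $U\ne\emptyset$ be the set of vertices of degree at least 3. If $|U|\le n^{0.4}$, a fixed $u\in U$ has a neighbour in $U$ with probability $\tO(n^{-0.6})$, and we are done.

Otherwise fix $k=n^{0.35}$ vertices of $U$, expose three random edges at each, and sample $k$ more random edges. The estimate for separation and the shuffling property apply to this sample as well. Outside a negligible event, a fraction $\Omega(n^{-0.1}/\D)$ of the $5k$ leaves have degree 2. After shuffling, each fixed vertex receives three such leaves with probability $\Omega(n^{-0.3}/\D^3)$. These $k$ events are pairwise negatively correlated, so Chebyshev's inequality finishes the proof.
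\end{proof}

From now on we assume that at most $n^{0.9}$ vertices have degree 2.

\subsection{Marks}

A \emph{random link} is a path $pww'p'$ obtained from a random edge $ww'$ by exposing one further edge at each end. We call $w,w'$ its \emph{centres}, $ww'$ its \emph{middle edge}, and the other two edges \emph{outer}. A \emph{mark} is a link with one of the patterns
$$
111,\qquad 101,\qquad 1{*}1,\qquad 0{*}0 .
$$
The three symbols refer to the three edges, and mean required (1), forbidden (0) or unrestricted ($*$).

For a family $\om$ of vertex-disjoint marks, let $H_\om$ be $G$ without the required and forbidden edges. Let $b_\om(v)$ be 2 minus the number of required edges at $v$, and put $D(\om)=D(H_\om,b_\om,b_\om)$. An \emph{$\om$-matching} is a subgraph $F\subseteq H_\om$ with $d_F\le b_\om$. A vertex is \emph{deficient} if $d_F(v)<b_\om(v)$. The deficiency $\df(F)=\sum_v(b_\om(v)-d_F(v))$ is always even, and $F$ is an \emph{$\om$-factor} if it is zero.

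Random links are always sampled independently given $G$, with patterns chosen independently of $G$ and the links. All our samples have at most $O(n^{0.06})$ pieces, so they are separated with probability $1-\tO(n^{-0.88})$. This error is absorbed by all estimates below, and we work on the event that they are separated.

\section{Proof of Theorem~\ref{thm:main}}

The three steps of the outline are the following propositions. Their proofs are postponed to Sections~\ref{sec:flex}--\ref{sec:acyclic}.

\begin{proposition}\label{prop:flex}
Let $L=n^{0.02}$, and let $\om$ consist of $L$ random links, each given pattern $111$ or $101$ by a fair coin. Then $\BB\cap\{D(\om)>L^{0.99}\}$ is negligible.
\end{proposition}

\begin{proposition}\label{prop:few}
Let $\om$ consist of at most $n^{0.03}$ random marks. Outside a negligible event, if $D(\om)\le n/100$ then some $\om$-matching $F$ has $\df(F)\le D(\om)+n^{0.001}$ and at most $n^{0.001}$ cycles.
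\end{proposition}

\begin{proposition}\label{prop:acyclic}
Let $L\in\{n^{0.005},n^{0.02}\}$ and let $\om$ consist of at most $n^{0.02}$ random marks. Let $\lambda_1,\dots,\lambda_L$ be further random links and let $s\in\{0,1\}^L$ be uniform. Form $\om_0$ by adding every $\lambda_i$ to $\om$ with pattern $1{*}1$, and form $\om_s$ by adding every $\lambda_i$ with pattern $1s_i1$.

If $\BB\cap\{D(\om_s)>L^{0.995}\}$ is negligible, then so is the event that $\BB$ holds and there is no acyclic $\om_0$-factor.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $L=n^{0.005}$ and sample $T=L^2$ groups of $L$ random links each. Fix one group, and give the links of all other groups the pattern $0{*}0$.

First give each link of the fixed group the pattern $111$ or $101$ at random, and call the resulting $L^3$ marks $\om'$. Add $L'=n^{0.02}$ further marks as in Proposition~\ref{prop:flex}. On $\BB$, outside a negligible event, the combined family has $D\le (L')^{0.99}+O(L^3)\le(L')^{0.995}$. Apply Proposition~\ref{prop:acyclic} with $L'$ links, and add their outer edges to the factor it provides. This gives an $\om'$-factor. Hence $\BB\cap\{D(\om')>0\}$ is negligible.

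We can therefore apply Proposition~\ref{prop:acyclic} again, now with the fixed group as $\lambda_1,\dots,\lambda_L$. Let $H_0$ be $G$ without the outer edges of all groups. Call a group \emph{good} if $H_0$ has a spanning system of disjoint paths whose ends are exactly the $4L$ vertices of the group. We have shown that it is negligible that $\BB$ holds and the fixed group is not good. By Markov's inequality, it is negligible that $\BB$ holds and fewer than $T/2$ groups are good.

Now condition on $H_0$, the centres, and the set of leaves of each group. This determines which groups are good, and we fix a path system for each of them. By shuffling, the outer edges of each group form a uniform bijection between its $2L$ centres and its $2L$ leaves, independently for different groups. Expose this bijection for a good group one centre at a time. When $r$ leaves remain, at most one of them closes a cycle with the path system. So with probability at least $\prod_{r=2}^{2L}(1-1/r)=1/(2L)$ no cycle closes before the last step, and we get a Hamilton cycle. If at least $T/2$ groups are good, all of them fail with probability at most $e^{-L/4}$.
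\end{proof}

\section{Proof of Proposition~\ref{prop:flex}}\label{sec:flex}

\subsection{Types}

Call $y$, or a pair $(X,Y)$, \emph{optimal} if it attains $D(I)$. The function $g$ is supermodular in $(X,Y)$, so optimal pairs are closed under coordinatewise unions and intersections. The \emph{type} of a vertex is
$$
\t(v)=\min\{y_v: y\text{ optimal}\}.
$$
To \emph{loosen} $v$ is to decrease $b^-(v)$ by one. To \emph{lower} $v$ is to decrease both $b^-(v)$ and $b^+(v)$ by one, which adds $-y_v$ to $\val(y)$.

\begin{lemma}\label{lem:types}
\begin{enumerate}[(i)]
\item Lowering $v$ changes $D$ by $-\t(v)$.
\item Both $\one[\t(v)=1]$ and $\one[\t(v)=-1]$ are non-decreasing in $b^-(v')$ and non-increasing in $b^+(v')$, for all $v'\ne v$.
\item The smallest optimal pair $(X,Y)$ has $X=\{\t=1\}$ and $Y\subseteq\{\t=-1\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Loosening $v$ reduces $D$ by $\one[\t(v)=1]$. Decreasing $b^+(v)$ afterwards raises $D$ by one if some optimal $y$ of the loosened instance has $y_v=-1$, and otherwise does not change it.

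Both changes cannot be nonzero. If they were, the loosened instance would have an optimal pair with $v\in X$ and one with $v\in Y$. Their union would be optimal with $v\in X\cap Y$, contradicting \eqref{eq:g}. It follows that the second change equals $\one[\t(v)=-1]$, which proves (i).

The function $g$ is jointly supermodular in $(X,Y,b^-,-b^+)$, and maximising over $(X,Y)$ preserves supermodularity \cite{Topkis}. The two indicators are increments of $D$ in the coordinates $b^-(v)$ and $-b^+(v)$, so (ii) follows. By \eqref{eq:g} the smallest optimal pair is disjoint, which gives (iii).
\end{proof}

\subsection{Probes}

Let $P=\sqrt L$. Sample three \emph{blocks} of $P$ random edges each, list the $2P$ ends in each block, and choose $r_1,r_2\in[P]$ uniformly. For $0\le t\le L$ define an instance $I_t$ as follows. Start from the instance given by the first $t$ marks of $\om$, and delete the edges of all blocks. Loosen the first $r_1$ vertices of block~1. Lower the first $r_2$ vertices of block~2 and loosen its other vertices. Leave block~3 untouched.

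Fix $t$ and write $I=I_t$. There is a number $K=\Theta(L)$ such that $\BB$ implies $D(I)\le K/2$.

A \emph{probe} is a further sample consisting of one or two edges with no inner vertices, or of one edge with a star at one or both ends. Let $I^-$ be $I$ with the edges and inner vertices of the probe deleted. Let $Z$ consist of the leaves of the probe and the vertex $z_0$ in some prescribed position of block~3. Say that $Z$ is \emph{rigid} if, in $I^-$, lowering any set $J$ of at most five vertices of $Z$ leaves the types of $Z\setminus J$ unchanged.

\begin{lemma}\label{lem:rigid}
The set $Z$ is rigid with probability $1-\tO(1/P)$.
\end{lemma}
\begin{proof}
There are $\tO(1)$ choices of positions for $J$ and for $z\in Z\setminus J$, so fix one. By shuffling, we may exchange $J$ with the $|J|$ vertices that follow position $r_1$ in block~1. This does not change $I^-$, and loosening $J$ becomes increasing $r_1$ by $|J|$. By Lemma~\ref{lem:types}~(ii) the type of $z$ changes at most twice as $r_1$ increases. So loosening $J$ changes it with probability at most $10/P$.

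Once $J$ is loosened, exchange it instead with the $|J|$ loosened vertices that follow position $r_2$ in block~2. Passing from loosened to lowered on $J$ becomes increasing $r_2$ by $|J|$, and the same bound applies.
\end{proof}

\begin{lemma}\label{lem:formula}
Suppose $Z$ is rigid, and let $\t$ denote types in $I^-$. Form $I'$ from $I^-$ by restoring the inner vertices and any of the probe's edges, after possibly permuting its leaves, and then possibly lowering $z_0$ or one inner vertex. Put $\Gamma=\val_{I'}-\val_{I^-}$, which depends only on the labels of $Z$ and the inner vertices. Then
$$
D(I')=D(I^-)+\max\{\Gamma(y): y=\t\text{ on }Z\}.
$$
\end{lemma}
\begin{proof}
For each $z\in Z$ of type $-1$, take the smallest optimal pair of the instance with $z$ lowered. This pair is optimal for $I^-$ and has $z\in Y\setminus X$. Let $(X,Y)$ be the union of all these pairs and of the smallest optimal pair of $I^-$. By rigidity and Lemma~\ref{lem:types}~(iii), $X\cap Z$ and $Y\cap Z$ are the vertices of $Z$ of types $1$ and $-1$. Thus $\one_X-\one_Y$ is optimal for $I^-$ and equals $\t$ on $Z$. This proves the lower bound on $D(I')$.

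For the upper bound, at each inner vertex $v$ delete all edges to leaves except those to two leaves of largest type. This can only increase $\Gamma$. It does not change the maximum in the statement: if a deleted edge would have a positive cost, then so do both kept edges, and decreasing $y_v$ by one does no harm.

Now $\Gamma$ depends on a set $Z'$ of at most five vertices of $Z$, and is non-increasing and 1-Lipschitz in each of their labels. Given $y$, let $J=\{z\in Z':y_z<\t(z)\}$. Rigidity and Lemma~\ref{lem:types}~(i) show that lowering $J$ changes $D(I^-)$ by $-\sum_{z\in J}\t(z)$. Hence
$$
\val_{I^-}(y)\le D(I^-)-\sum_{z\in J}(\t(z)-y_z).
$$
Replacing $y$ by $\t$ on $Z'$ reduces $\Gamma$ by at most the same sum, and the bound follows.
\end{proof}

Let $\mu$ be the empirical distribution of (degree in $G$, type in $I$) over block~3. Let $\mu^-$ be the empirical distribution of (degree in $G$, type in $I^-$) over block~3 and the leaves of the probe. Lemma~\ref{lem:formula} shows that $z_0$ has the same type in $I$ and $I^-$ when $Z$ is rigid. Together with shuffling, this gives two facts.
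\begin{enumerate}[(F1)]
\item $\E\|\mu-\mu^-\|_1=\tO(1/P)$.
\item Given $I^-$, $\mu^-$ and the inner vertices, the pairs (degree, type in $I^-$) at the leaves of the probe are within total variation distance $\tO(1/P)$ of independent samples from $\mu^-$.
\end{enumerate}

\subsection{Equations for the types}\label{sec:equations}

Let $q_d$ be the probability that the first end of a random edge has degree $d$, so $q_2\le n^{-0.1}$. The degree marginal of $\mu$ is within $\tO(P^{-1/2})$ of $q$ in expectation. Define
$$
\a=\mu(\t=1),\qquad \a'=\mu(\t\ge0),\qquad f_d(x)=\Prob{\Bin(d-1,x)\le1}.
$$

\begin{claim}\label{cl:star}
For every $d$, both $\mu(d,\t=1)-q_df_d(\a')$ and $\mu(d,\t\ge0)-q_df_d(\a)$ have expected absolute value $\tO(P^{-1/2})$.
\end{claim}
\begin{proof}
Let $vv'$ be a random edge, and let $A$ be the event that $d(v)=d$ and $v$ has type 1 in $I-vv'$. Let $\phi$ be a bounded, $\tO(1)$-Lipschitz function of $\mu$. Using the edge alone as a probe, (F1) and (F2) give
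$$
\E[\phi\one_A]=\E[\phi\,\mu(d,\t=1)]+\tO(1/P).
$$
Next use the edge with a star at $v$. By Lemma~\ref{lem:formula}, the type of $v$ in $I-vv'$ is the least maximiser of $2y-\sum_z(y+\t(z))_+$, summed over the other $d(v)-1$ neighbours $z$. So it is 1 exactly when at most one $z$ has type $\ge0$, and it is $\ge0$ exactly when at most one $z$ has type 1. Since $d(v)$ has law $q$ independently of $I$,
$$
\E[\phi\one_A]=\E[\phi\,q_df_d(\a')]+\tO(1/P).
$$
Taking $\phi=\mu(d,\t=1)-q_df_d(\a')$ gives $\E\phi^2=\tO(1/P)$. The second statement is proved in the same way.
\end{proof}

With $d$ distributed according to $q$, put
\begin{equation}\label{eq:h}
h(x)=-\Cov(d,f_d(x))=\sum_{d<d'}q_dq_{d'}(d'-d)\big(f_d(x)-f_{d'}(x)\big)\ge0 .
\end{equation}

\begin{claim}\label{cl:stein}
$\E\big[\one[D(I)\le K]\,h(\a)h(\a')\big]=\tO(P^{-1/2})$.
\end{claim}
\begin{proof}
Choose an integer $K'\in[2K,3K]$ with $\Prob{|D(I)-K'|\le20}=O(1/K)$, and let $S=\min\{D(I),K'\}$. Sample $N=L^3$ further pairs of edges $u_iv_i,u_i'v_i'$, and put
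$$
\xi_i=(d(u_i)-d(u_i'))(d(v_i)-d(v_i')).
$$
Exchanging the leaves $v_i$ and $v_i'$ preserves the measure, changes the sign of $\xi_i$, and fixes every other $\xi_k$. So the $\xi_i$ are orthogonal, and by symmetry
$$
|\E[S\xi_1]|=N^{-1}\Big|\E\Big[S\sum_i\xi_i\Big]\Big|=\tO(K/\sqrt N)=\tO(1/P).
$$
Drop the index 1, and let $I'$ and $S'$ be the result of exchanging $v$ and $v'$. Then $\E[(S'-S)\xi]=-2\E[S\xi]=\tO(1/P)$.

We calculate this expectation again, using the two edges as a probe. Let $a_z=\one[\t(z)=1]$ and $a'_z=\one[\t(z)\ge0]$, with types taken in $I^-$. Note that $(\t(u)+\t(v))_+=a_ua'_v+a'_ua_v$. When $Z$ is rigid, Lemma~\ref{lem:formula} gives
$$
D(I')-D(I)=(a_u-a_{u'})(a'_v-a'_{v'})+(a'_u-a'_{u'})(a_v-a_{v'}).
$$
Always $|S'-S|\le4$, and with probability $1-O(1/K)$ we have $S'-S=(D(I')-D(I))\one[D(I^-)<K']$. By (F2),
$$
\E[(S'-S)\xi]=8\,\E\big[\one[D(I^-)<K']\Cov_{\mu^-}(d,a)\Cov_{\mu^-}(d,a')\big]+\tO(1/P).
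$$
By (F1) and Claim~\ref{cl:star}, the two covariances are $-h(\a')$ and $-h(\a)$, up to errors of mean size $\tO(P^{-1/2})$. Finally $h\ge0$, and $D(I)\le K$ implies $D(I^-)<K'$.
\end{proof}

\begin{claim}\label{cl:trivial}
Let $\eta=P^{-1/40}$. Then $\E\big[\one[D(I)\le K]\,\mu(\t\ne0)\big]=\tO(\eta)$.
\end{claim}
\begin{proof}
Claim~\ref{cl:star} and $1-f_d(\a)\le\D\a$ show that $1-\a'\le\D\a$, up to an error of mean size $\tO(P^{-1/2})$. So it suffices to prove that $\Prob{D(I)\le K,\ \a\ge\eta}=\tO(\eta)$. By Markov's inequality we may also assume $|\a-\sum_dq_df_d(\a')|\le\eta/4$. When $\a\ge\eta$, this gives
\begin{equation}\label{eq:mass}
\sum_{d\ge3}q_df_d(\a')\ge\eta/2 .
\end{equation}

{\bf Case 1.} Suppose $q_d\le1-\eta^5$ for all $d$. By \eqref{eq:mass} there is $k\ge3$ with $q_kf_k(\a')\ge\eta/(2\D)$. For $d\ge2$ we have
$$
f_d(x)-f_{d+1}(x)=x\Prob{\Bin(d-1,x)=1}\ge x^2f_d(x)/2 .
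$$
Hence $|f_k(x)-f_d(x)|\ge x^2f_k(x)/2$ for all $d\ge2$ with $d\ne k$. Since $\eta\le\a\le\a'$ and $f_k$ is decreasing, \eqref{eq:h} shows that $h(\a)$ and $h(\a')$ are both at least $\eta^8/(4\D)$. By Claim~\ref{cl:stein}, the probability in question is $\tO(P^{-1/2}\eta^{-16})=\tO(\eta)$.

{\bf Case 2.} Suppose $q_k>1-\eta^5$ for some $k$, so that $k\ge3$. Let $y$ be optimal for $I$ and put $\Sigma=\sum_{uv\in G}(y_u+y_v)_+$. Then
$$
0\le\val_I(y)\le2\sum_vy_v-\Sigma+O(L),\qquad k\sum_vy_v\le\sum_vd(v)y_v+\D\eta^5M\le\Sigma+\D\eta^5M .
$$
As $k\ge3$, we get $\Sigma=\tO(\eta^5M)$. So a random edge has both ends of type 1 in $I$ with probability $\tO(\eta^5)$.

Probe this edge with a star at both ends. If $Z$ is rigid and all leaves have type $-1$, then Lemma~\ref{lem:formula} shows that both ends have type 1 in $I$. Both ends have degree $k$ with probability $1-O(\eta^5)$, so (F1) and (F2) give $\E(1-\a')^{2(k-1)}=\tO(\eta^5)$. On the other hand, \eqref{eq:mass} implies $\eta/3\le f_k(\a')\le\D(1-\a')^{k-2}$, and hence $(1-\a')^{2(k-1)}\ge(\eta/3\D)^4$. Markov's inequality finishes the proof.
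\end{proof}

\subsection{Adding the marks}

Generate mark number $t+1$ from a probe with a star at both ends. On $\BB$ we have $D(I^-)\le3K/4$, and this inequality implies $D(I)\le K$. By Claim~\ref{cl:trivial}, (F1), (F2) and Lemma~\ref{lem:rigid}, the following holds on $\BB$ outside an event of probability $\tO(\eta)$: the set $Z$ is rigid, all leaves have type 0, and both centres have degree at least 3.

In that case Lemma~\ref{lem:formula} gives $D(I_t)\ge D(I^-)$. Choose edges of the probe that respect the pattern of the mark and give both centres degree 2. They cover a set $J$ of at most four leaves. Bound $(y_u+y_v)_+$ from below by $y_u+y_v$ on the chosen edges and by 0 on the others. This gives
$$
\val_{I_{t+1}}(y)\le\val_{I^-}(y)-\sum_{z\in J}y_z .
$$
By rigidity the right side is at most $D(I^-)$. Thus $D(I_{t+1})\le D(I_t)$.

In every case one mark changes $D$ by $O(1)$. The blocks change it by $O(P)$. Summing over $t$,
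$$
\E[\one_\BB D(\om)]\le O(P)+\tO(\eta L)=\tO(L^{1-1/80}),
$$
and Proposition~\ref{prop:flex} follows from Markov's inequality. \qed

\section{Proof of Proposition~\ref{prop:few}}\label{sec:few}

Condition on the links being given vertex-disjoint paths. Then $G$ is uniform among the graphs with degrees $\bd$ that contain them. Our switchings will not touch the edges of the links.

Give the edges of $H_\om$ independent weights $\rho_e$ with density $e^{-|\rho|}/2$. Let $x$ maximise $\sum_e(n^3+\rho_e)x_e$ over the polytope in \eqref{eq:LP}. Almost surely $x$ is unique, and so it is a vertex of the polytope. Its entries therefore lie in $\{0,\frac12,1\}$, and the edges of value $\frac12$ form vertex-disjoint odd cycles (see \cite{Schrijver}). We call these \emph{half-cycles}.

Let $\EE$ be the event that the links are separated, $D(\om)\le n/100$, and $|\rho_e|\le\ln^2n$ for all $e$. On $\EE$, the point $x$ attains the minimum in \eqref{eq:LP}. Let $F$ consist of the edges of value 1 and a maximum matching of each half-cycle, chosen by a fixed rule. If there are $N$ half-cycles, then $\df(F)=D(\om)+N$ on $\EE$. By Markov's inequality, the proposition follows from the next two claims.

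\begin{claim}
The expectation of $\one_\EE$ times the number of cycles of $F$ is $\tO(1)$.
\end{claim}
\begin{proof}
At most ten cycles are longer than $n/10$. Let $C$ be a cycle of length $r\le n/10$. Call an edge \emph{usable} if it has value 1 and lies on no link. The edges of $F$ of value $\frac12$ form a matching, and the link edges in $H_\om$ form an induced matching. So $C$ has at least $r/4$ usable edges $uv$.

On $\EE$ there are at least $0.49n$ edges of value 1. Given $uv$, we can therefore choose in at least $n/4$ ways a usable edge $u'v'$ outside $C$ such that replacing $uv,u'v'$ by $e_1=uu'$ and $e_2=vv'$ keeps $G$ simple. Let the new edges inherit the old weights and values, and call the resulting point $x'$.

Feasible points of the new graph with $x_{e_1}=x_{e_2}$ correspond to feasible points of the old graph with the same objective value. So $x'$ is the unique maximiser on this hyperplane. We claim that it is also the unique maximiser subject to $x_{e_1}=1$, or else subject to $x_{e_2}=1$. If not, there are two points at least as good as $x'$, one with $x_{e_1}=1>x_{e_2}$ and one with $x_{e_2}=1>x_{e_1}$. A convex combination of them lies on the hyperplane and differs from $x'$, a contradiction.

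Thus the new weighted graph, together with the appropriate one of the two oriented edges, determines $x'$ and its rounding. The other edge is then found by walking $r-1$ steps along the rounding. So each weighted graph arises in $O(M)$ ways, and the switching preserves the probability density. If $C_r$ counts the cycles of length $r$, we get $(rn/16)\,\E[\one_\EE C_r]=O(M)$. Summing over $r$ gives $O(\D\ln n)$.
\end{proof}

\begin{claim}
$\E N=\tO(1)$.
\end{claim}
\begin{proof}
On each half-cycle, the equations $\zeta_u+\zeta_v=\rho_{uv}$ have a unique solution. By complementary slackness, $\zeta_v+n^3/2$ is the optimal dual variable at $v$. Since the cycle is odd, some edge has $\zeta_u\zeta_v\ge0$. If all weights are at most $\ln^2n$ in modulus, this edge or the next one lies on no link and has $|\zeta_u|,|\zeta_v|\le2\ln^2n$.

Cover $[-2\ln^2n,2\ln^2n]^2$ by unit squares. Fix a square $Q$ and a power of two $B\le 2n$. A \emph{$Q$-edge} is an oriented edge $uv$ of a half-cycle, on no link, with $(\zeta_u,\zeta_v)\in Q$. Let $N'$ count the half-cycles whose number of $Q$-edges lies in $[B,2B)$.

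Suppose $N'\ge100\D$. In at least $(N'B/2)^3$ ways we can pick $Q$-edges $u_iv_i$, $i\in\mathbb Z_3$, on three different such cycles so that replacing them by the edges $u_iv_{i+1}$ keeps $G$ simple. Give each new edge the value $\frac12$ and the weight $\zeta_{u_i}+\zeta_{v_{i+1}}$. The same dual solution certifies that the new point is optimal. The three cycles have merged into one half-cycle, which has at most $6B$ $Q$-edges, including the three new ones.

The incidence matrix of an odd cycle has determinant $\pm2$. So the change of weights is a linear bijection with determinant $\pm1/4$. It moves three weights by at most 1 each, which changes the density by a factor of at most $e^3$. To reverse the switching we choose a half-cycle and three of its at most $6B$ $Q$-edges. Hence
$$
\E\big[(N')^3\one[N'\ge100\D]\big]=O(\E N).
$$
There are $O(\ln^5n)$ pairs $(Q,B)$, and some weight exceeds $\ln^2n$ with probability less than $1/n$. So $\E N\le\tO(1)\,(1+(\E N)^{1/3})$, which proves the claim.
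\end{proof}

\section{Proof of Proposition~\ref{prop:acyclic}}\label{sec:acyclic}

Let $\e=L^{-0.002}$, and fix a constant $j$ with $\e^j\le n^{-4}$. Choose constants $j\ll R_1\ll R_2\ll R\ll\Lambda$, each sufficiently large in terms of the previous one.

Let $W$ be the set of middle edges of $\lambda_1,\dots,\lambda_L$. In this section $F$ denotes an $\om_0$-matching. Since $b_{\om_0}=1$ at the centres of these links, $F\cup W$ has maximum degree at most 2. Define
$$
\cost(F)=\Lambda\df(F)+\#\{\text{cycles of }F\cup W\}.
$$
Say that $F$ \emph{agrees} at $i$ if it contains the middle edge of $\lambda_i$ exactly when $s_i=1$. Let $\Psi(t)$ be the least cost of an $F$ that agrees on $[t]$. This is a non-decreasing, integer-valued function of $t$.

We first bound $\Psi(L)$. Take the $\om_s$-matching from Proposition~\ref{prop:few}, chosen as a function of $H_{\om_s}$ and $b_{\om_s}$, and add the middle edges with $s_i=1$. Adding the rest of $W$ may create further cycles. Permuting the halves $w'p'$ among the links with $s_i=0$ preserves the measure, $H_{\om_s}$ and $b_{\om_s}$. So the remaining middle edges form a uniform bijection, and they create at most $1+\ln L$ cycles in expectation. By the hypothesis of the proposition, $\BB\cap\{\Psi(L)>L^{0.996}\}$ is negligible.

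By Lemmas~\ref{lem:edges} and~\ref{lem:two}, outside a negligible event every ball of radius $R$ in $G$ is of one of the following kinds:
\begin{enumerate}[(a)]
\item a tree that meets no mark;
\item a tree that meets exactly one mark and has no vertex of degree 2 in $G$;
\item a unicyclic graph that meets no mark and has no vertex of degree 2 in $G$.
\end{enumerate}
Let $\EE$ be the event that this holds, $\BB$ holds, $\Psi(L)\le L^{0.996}$, and there is no acyclic $\om_0$-factor. We must show that $\EE$ is negligible.

\subsection{Certificates}

A \emph{certificate} is a pair $\s=(\pi,k)$, where $k\le n$ is a non-negative integer and $\pi$ has one of the following two forms. With it we associate a family $\FF_\s$.
\begin{itemize}
\item[(C)] $\pi$ is an oriented path with $3j$ edges, or a rooted oriented cycle with at most $R_1$ edges. Then $\FF_\s$ consists of those $F$ of cost at most $k$ in which $\pi$ is contained in a cycle of $F$.
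\item[(P)] $\pi$ is a pair of disjoint oriented paths with $2j$ edges each. Then $\FF_\s$ consists of those $F$ of cost at most $k$ for which both paths start at deficient vertices and alternate, beginning with an edge outside $F$.
\end{itemize}
Call $\s$ \emph{valid at $t$} if some member of $\FF_\s$ agrees on $[t]$, the subgraph $\pi$ has distance at least 3 from all marks, and
\begin{itemize}
\item in form (C), $k=\Psi(t)$;
\item in form (P), $k=\Psi(t)+\Lambda/2$ and no edge joins the two paths.
\end{itemize}

\begin{lemma}\label{lem:cert}
On $\EE$ there is a valid certificate at every $t$.
\end{lemma}
\begin{proof}
We use one simple fact. In a tree or unicyclic graph, a trail is a union of a bounded number of geodesics, so it has only $O(r)$ vertices within distance $r$ of any given vertex.

Let $F$ attain $\Psi(t)$. If $\df(F)=0$ then $F$ contains a cycle. A cycle with at most $R_1$ edges is far from all marks. A longer cycle contains a path with $3j$ edges at distance at least 3 from all marks. In both cases we obtain a certificate of form (C).

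Suppose $\df(F)\ge2$. For each vertex $v$ there is a subgraph $F_v\subseteq H_{\om_0}$ that agrees with $s$ near $v$ and has degree exactly $b_{\om_0}$ at all vertices within distance less than $R/2$ of $v$. Indeed, if the ball of radius $R/2$ is a tree that meets no mark, then a fractional 2-factor of $G$ gives a fractional solution, and trees are bipartite, so there is an integral one. Otherwise all nearby degrees are at least 3. We then take the cycle, or the edges of the mark in accordance with its pattern and $s$ (using the middle edge if it is unrestricted), and extend greedily outwards.

Let $v,v'$ carry two units of deficiency, possibly with $v=v'$. Follow an alternating trail in $F\triangle F_v$ from $v$, starting with an edge outside $F$. If it gets stuck within $R_2$ steps, it is augmenting, and flipping it reduces the cost by at least $2\Lambda-R_2$. This is impossible, so we get a trail with $R_2$ edges. It contains a path with $2j$ edges that starts after an even number of steps, has distance at least 3 from all marks, and has distance more than $R_1+2$ from $v'$. Flip the part of the trail before this path, which makes the first vertex of the path deficient.

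Repeat the argument from $v'$ with a trail of $R_1$ edges. It again cannot be augmenting, and it stays away from the first path. This gives the second path. The cost has increased by at most $R_1+R_2\le\Lambda/2$, so we have a certificate of form (P).
\end{proof}

\subsection{Stiff links}\label{sec:stiff}

Given $t$ and $\s$, call an index $i\le t$ \emph{stiff} if no member of $\FF_\s$ agrees on $[t]\setminus\{i\}$ and disagrees at $i$. On $\EE$, let $t^+$ be the largest index with $\Psi(t^+)=\Psi(t)$. Let $\s(t)$ be the first certificate, in some fixed order, that is valid at $t^+$. It is also valid at $t$.

\begin{lemma}\label{lem:stiff}
There is a deterministic $t\in(L/2,L]$ for which the following event is negligible: $\EE$ holds and more than $\e L$ indices are stiff for $\s(t)$.
\end{lemma}
\begin{proof}
Condition on $G$, $\om$ and the links. The families $\FF_\s$ do not depend on $s$, which we reveal one coordinate at a time. Call step $i$ \emph{forced} for $\s$ if the members of $\FF_\s$ that agree on $[i-1]$ all treat the middle edge of $\lambda_i$ in the same way. At a forced step they are all eliminated with probability $1/2$. There are $n^{O(1)}$ certificates. So with probability $1-O(n^{-10})$, no family has a member that survives $\ln^2n$ forced steps.

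If the index $t$ itself is stiff for $\s(t)$, then step $t$ is forced for $\s(t)$. On $\EE$, the certificate $\s(t)$ is constant on each of the at most $L^{0.996}+1$ intervals on which $\Psi$ is constant, and a member of its family survives to the end of the interval. Hence
$$
\sum_{t\le L}\Prob{\EE,\ t\text{ is stiff for }\s(t)}=\tO(L^{0.996}),
$$
and some term with $t>L/2$ is $\tO(L^{-0.004})$. Both $\EE$ and $\s(t)$ are invariant under permutations of the first $t$ pairs $(\lambda_i,s_i)$. So this term is the expected fraction of stiff indices on $\EE$, and Markov's inequality applies.
\end{proof}

\subsection{Hiding a certificate among the links}

Fix $t$ as in Lemma~\ref{lem:stiff}. Let $\EE'$ be the event that $\EE$ holds, at most $\e L$ indices are stiff for $\s=\s(t)=(\pi,k)$, and each of the values 0 and 1 occurs at least $L/5$ times in $s_1,\dots,s_t$. It remains to show that $\EE'$ is negligible.

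We select pairs $(v_a,v_a')$ of vertices of $\pi$, each vertex having two edges in $\pi$.
\begin{itemize}
\item If $\pi$ is a path $z_0\cdots z_{3j}$, take the $j$ pairs $(z_{3a-2},z_{3a-1})$.
\item If $\pi$ is a cycle, take one pair, consisting of its first two vertices.
\item If $\pi$ consists of two paths $z_0\cdots z_{2j}$ and $z'_0\cdots z'_{2j}$, take the $j$ pairs $(z_{2a-1},z'_{2a-1})$.
\end{itemize}
For the selected pairs choose distinct indices $i_a\le t$, with $s_{i_a}=1$ in form (C) and $s_{i_a}=0$ in form (P). Let $w_a,w_a'$ be the centres of $\lambda_{i_a}$.

Now \emph{exchange} $v_a$ with $w_a$, and $v'_a$ with $w'_a$, in the edges of $\pi$ and of the chosen links. All other edges stay as they are. By the distance conditions, the result is a simple graph $G^*$ with degrees $\bd$. It carries vertex-disjoint links, the chosen ones now having centres $v_a,v_a'$, and it contains the image $\pi^*$ of $\pi$. The probability of the new configuration is at least $\D^{-2j}$ times that of the old one. Put $\s^*=(\pi^*,k)$ in form (C), and $\s^*=(\pi^*,k+\Lambda/2)$ in form (P).

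\begin{claim}\label{cl:hide}
In the new configuration every $i_a$ is stiff for $\s^*$, and at most $\e L+j$ indices are stiff for $\s^*$.
\end{claim}
\begin{proof}
Suppose $F\in\FF_\s$ agrees at all the $i_a$. Performing the exchange on those edges of $F$ that lie in $\pi$ or are chosen middle edges gives an $\om_0$-matching of $G^*$ with the same deficiency. In form (C) the cost is unchanged, and in form (P) it changes by $O(j)$. So the image lies in $\FF_{\s^*}$. Hence an index other than the $i_a$ that was not stiff for $\s$ is not stiff for $\s^*$.

Next suppose that $F^*\in\FF_{\s^*}$ agrees on $[t]$ except at $i_a$. We find an $F$ in $G$ that agrees on $[t]$ and has cost less than $\Psi(t)$, which is a contradiction.

In form (C), $\pi^*$ lies on a cycle $C$ of $F^*$, and $v_av_a'\notin F^*$. Undo the exchange. The edge $w_aw'_a$ of $C$ is replaced by $v_av_a'$, which we omit, and we include $w_aw_a'$ as a middle edge. The resulting $F$ agrees on $[t]$ and has the same deficiency as $F^*$. In the union with the middle edges, the cycle $C$ has disappeared, and the edge $v_av_a'$ has been replaced by a path around the rest of $C$. So $\cost(F)=\cost(F^*)-1<\Psi(t)$.

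In form (P) we have $v_av_a'\in F^*$. Delete this edge and undo the exchange. Now $v_a$ and $v_a'$ are deficient, so $z_0\cdots z_{2a-1}$ and $z'_0\cdots z'_{2a-1}$ are disjoint augmenting paths. Flipping both gives an $F$ that agrees on $[t]$ and has $\df(F)=\df(F^*)-2$. Only $O(j)$ edges have changed, so
$$
\cost(F)\le\Psi(t)+\Lambda-2\Lambda+O(j)<\Psi(t).\qedhere
$$
\end{proof}

We finish by counting exchanges. Suppose first that $\pi$ is a path or a pair of paths. Each configuration in $\EE'$ admits at least $(L/6)^j$ exchanges. To reverse one, we choose $\s^*$ in $\tO(n^3)$ ways. By Claim~\ref{cl:hide} we then choose the indices $i_a$ in at most $(\e L+j)^j$ ways. So this part of $\EE'$ has probability $\tO(n^3\e^j)=\tO(1/n)$.

Suppose instead that $\pi$ is a cycle. There are at least $L/5$ exchanges. To reverse one, we choose a rooted oriented cycle $\pi^*$ of $G^*$ with at most $R_1$ edges, and the expected number of these is $\tO(1)$. The number $k$ is then determined. Indeed, the exchange preserves costs, so $k$ is the least cost of an $\om_0$-matching that contains $\pi^*$ and agrees on $[t]$. Finally there are at most $\e L+j$ choices for the index. So this part of $\EE'$ has probability $\tO(\e)$.

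Thus $\EE'$ is negligible. This proves Proposition~\ref{prop:acyclic}, and with it Theorem~\ref{thm:main}. \qed

\section{Concluding remarks}

For $3\le\D\le n^c$, the probability that $G_{n,\bd}$ is Hamiltonian is, up to $n^{-c}$, the probability that a flow problem is feasible. A formula for this probability in a given critical window is now a question about fractional 2-factors alone.

We have not tried to optimise $c$. The bound on $\D$ is used most heavily in Lemma~\ref{lem:cert}, which needs balls of a large constant radius to contain at most one cycle. We conjecture that the equivalence holds whp whenever $3\le\D\le n^{1-\e}$ for a fixed $\e>0$. It would also be interesting to know whether, for $\D>2k$, a fractional $2k$-factor whp guarantees $k$ edge-disjoint Hamilton cycles.

\end{document}
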